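\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\def\eps{\varepsilon}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\F{\mathbb{F}}
\def\E{\mathbb{E}}
\def\Pr{\mathbb{P}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cL{\mathcal{L}}
\def\cT{\mathcal{T}}
\def\bx{\mathbf{x}}
\def\by{\mathbf{y}}
\def\cyl{\mathrm{cyl}}
\DeclareMathOperator\spa{span}
\DeclareMathOperator\df{def}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\title{On the optimal bound in the Gowers--Wolf conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\psi_1,\ldots,\psi_t$ be integer linear forms with coefficients of size at most $L$ and with linearly independent $(s+1)$st powers. Altman proved the conjecture of Gowers and Wolf that $|\E_x\prod_i f_i(\psi_i(x))|\leq\eps$ as soon as one of the 1-bounded functions $f_i:[-N,N]\to\C$ has $U^{s+1}$-norm below some threshold $\delta$. We show that one may take $\delta=\eps^{C\log\min(L,1/\eps)}$ with $C=C(s,t)$, and that this is best possible up to the value of $C$.
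\end{abstract}

\section{Introduction}
Gowers and Wolf \cite{GW10} conjectured that an average $\E_x\prod_{i=1}^t f_i(\psi_i(x))$ over a system of linear forms is controlled by the $U^{s+1}$-norm whenever $\psi_1^{s+1},\ldots,\psi_t^{s+1}$ are linearly independent. For vector spaces over a fixed prime field this was established in \cite{GW11,HL11,HHL16}. Over the integers it was proved by Green and Tao \cite{GT10} under the flag condition, and by Altman \cite[Theorem 1.1]{A22} in general. Altman's theorem is qualitative: for each system and each $\eps>0$, it gives some $\delta>0$ such that a norm of at most $\delta$ forces an average of at most $\eps$.

Manners \cite[Questions 1.2 and 1.4]{M18} asked for the best possible $\delta$, and about its dependence on the size $L$ of the coefficients. The strongest general bound is also his \cite[Theorem 1.1.5]{M21}: in any $\F_p^n$, the average is at most $\min_i\|f_i\|_{U^{s+1}}^{\theta}$ with $\theta=(t\log 10L)^{-O(t^3)}$. (See \cite{CGS} for better exponents for special systems.) In the other direction, \cite[Theorem 1.7]{M18} gives systems modulo $p$, with $s=1$, for which $\theta$ must be $O(1/\log p)$. For six forms in three variables, the possibility of attaining this order is raised in \cite[Remark 1.9]{M18}.

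We determine the correct dependence on both $\eps$ and $L$, for every $s$. Write $[-N,N]:=\{-N,\ldots,N\}$, and extend functions on this set by zero.

\begin{thm}\label{t:main}
For all $s,t\geq1$ there is a constant $C$ with the following property. Let $L\geq2$, and let $\psi_1,\ldots,\psi_t:\Z^D\to\Z$ be linear forms with coefficients of magnitude at most $L$ such that $\psi_1^{s+1}\notin\spa(\psi_2^{s+1},\ldots,\psi_t^{s+1})$. Let $N\geq1$, let $f_1,\ldots,f_t:[-N,N]\to\C$ be 1-bounded, and let $0<\eps\leq1/2$. Then
\[\|f_1\|_{U^{s+1}[-N,N]}\leq\eps^{C\log\min(L,1/\eps)}\quad\Longrightarrow\quad\Big|\E_{x\in[-N,N]^D}\prod_{i=1}^tf_i(\psi_i(x))\Big|\leq\eps.\]
\end{thm}

\begin{thm}\label{t:lower}
For every $s\geq1$ there is $c>0$ with the following property. If $\min(L,1/\eps)\geq1/c$, then there is a system of $4s+4$ forms in four variables, with coefficients of magnitude at most $L$ and linearly independent $(s+1)$st powers, such that for every sufficiently large $N$ some 1-bounded $f_i:[-N,N]\to\C$ satisfy
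\[\|f_1\|_{U^{s+1}[-N,N]}\leq\eps^{c\log\min(L,1/\eps)}\quad\text{and}\quad\Big|\E_{x\in[-N,N]^4}\prod_if_i(\psi_i(x))\Big|>\eps.\]
For $\eps\leq L^{-20}$ the system depends only on $s$ and $L$.
\end{thm}

So the worst-case exponent has order exactly $1/\log L$, even if a multiplicative constant depending on the system is allowed. Moreover $\delta=\exp(-C\log^2(1/\eps))$ works for all coefficients at once, and this too is sharp. Theorem \ref{t:ff} below gives the exponent $\gg1/\log L$ over finite fields.

The hypothesis of Theorem \ref{t:main} concerns only $\psi_1$, as in \cite{HL11,HHL16} and \cite[Conjecture 1.1.7]{M21}. This generality costs nothing here. The point of the theorem is the bound, which is new already when all the powers are independent. We do not try to optimise the dependence of $C$ on $s$ and $t$, and our argument gives a much worse one than \cite{M21}.

Multiplying by an integer of size $L$ takes $O(\log L)$ additions, and this costs a factor $\log L$ in the exponent, as in \cite{B08,M21}. If the degree of the controlling norm is lowered one step at a time, these costs multiply. To make them add, we prove by induction on the degree that $f_1$ correlates with a \emph{bounded} function of degree $s$. The size of the correlation is independent of $L$, which enters only in the complexity of that function. This is done in Section \ref{s:ff}, where the main new step is the entropy argument of Lemma \ref{l:locate}. Theorems \ref{t:main} and \ref{t:lower} are proved in Sections \ref{s:int} and \ref{s:lower}.

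Several ideas are borrowed. Exchanging a function for a dual function is used in \cite{PP,M21}. Our frequency maps come from Gowers \cite{G01}, and our pure functions are a soft substitute for the nilcharacters of \cite{GTZ}. Cylinder products come from multiparty communication complexity \cite{BNS}. The recovery of a frequency in Lemma \ref{l:simulate} imitates the Bernstein--Vazirani algorithm \cite{BV}, and finding a decomposition by working at a generic point is in the spirit of \cite{CM}. In Section \ref{s:lower} a large integer plays the role of an indeterminate, as suggested by the work of Konyagin and {\L}aba on transcendental dilates \cite{KL}.

\subsection{Notation, conventions}
Implied constants may depend on $s$ and $t$, and those in a conclusion may depend on those in the hypotheses. They never depend on $L$, $\eps$ or the ambient group. With $0<\eps\leq1/2$ understood, a quantity is \emph{large} if it is at least $\eps^{O(1)}$, a set is \emph{dense} if its density is large, and $f,g$ \emph{correlate} if $|\E fg|$ is large.

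As in \cite{A22}, $\|f\|_{U^{s+1}[-N,N]}=\|f\|_{U^{s+1}(\Z/p\Z)}/\|1_{[-N,N]}\|_{U^{s+1}(\Z/p\Z)}$ for any $p>4N$.

The letter $G$ denotes a finite vector space over $\F_p$, with dual space $\widehat G$. We put $e(a):=\exp(2\pi ia/p)$ and $\widehat f(\zeta):=\E_xf(x)e(-\zeta\cdot x)$. Also $f^{[1]}:=f$, $f^{[-1]}:=\overline f$, $\Delta_hf(x):=f(x+h)\overline{f(x)}$, and $\Delta_z:=\Delta_{z_1}\cdots\Delta_{z_n}$ for $z\in G^n$. A linear form in $m$ variables defines a map $G^m\to G$, and coordinatewise a map $(G^m)^n\to G^n$.

A \emph{cylinder product} on $G^{k+1}$ is a function $\prod_{j=0}^kc_j$, where $c_j$ is 1-bounded and does not depend on the $j$th variable. Let $\|F\|_\cyl$ be the least $\ell^1$-norm of the coefficients in an expression of $F$ as a linear combination of cylinder products. For $f:G\to\C$ put
\[\|f\|_{(k)}:=\|f(x_0+\cdots+x_k)\|_\cyl.\]
The basic properties of these norms are in Lemma \ref{l:norms}.

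For $z\in G^n$ and $S\subset[n]:=\{1,\ldots,n\}$, let $z_S$ be $z$ with the coordinates outside $S$ set to zero. The \emph{$T$-box} spanned by $u,z\in G^n$ consists of the points $z_S+u_{S^c}$ with $S\subset T$. For a map $\zeta$ into an abelian group, put
\begin{equation}\label{e:mobius}
\partial_T\zeta(u,z):=\sum_{S\subset T}(-1)^{|T\setminus S|}\zeta(z_S+u_{S^c}),\qquad\text{so that}\qquad\zeta(z)=\sum_{T\subset[n]}\partial_T\zeta(u,z).
\end{equation}
We call $\zeta$ \emph{$T$-flat} on $E$ if this alternating sum vanishes on every $T$-box in $E$. It is then $T'$-flat for all $T'\supset T$. A map which does not depend on some coordinate in $T$ is $T$-flat. We omit $T$ when $T=[n]$.

An \emph{$l$-line} is obtained by fixing all coordinates but the $l$th. A map $\xi$ on $A\subset G^n$ is \emph{separately Freiman} if its restriction to each line is a Freiman homomorphism of order 3. If a line meets $A$ in $Y\subset G$, then the \emph{slope} $\lambda(y'-y):=\xi(y')-\xi(y)$ is well defined on $Y-Y$, and $\lambda(h+h')=\lambda(h)+\lambda(h')$ whenever all three terms are defined.

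\section{A strengthened result over finite fields}\label{s:ff}
Write $\Lambda(f_1,\ldots,f_t):=\E_{x\in G^D}\prod_if_i(\psi_i(x))$. This section is devoted to the following theorem.

\begin{thm}\label{t:ff}
Let $s\geq1$, $L\geq2$, and let $p\geq t-1$ be prime. Let $\psi_1,\ldots,\psi_t$ have integer coefficients of magnitude at most $L$, and suppose that
\begin{equation}\label{e:hyp}
\psi_1^{\otimes(s+1)}\notin\spa_{\F_p}\big(\psi_i^{\otimes(s+1)}:2\leq i\leq t\big).
\end{equation}
Let $f_1,\ldots,f_t:G\to\C$ be 1-bounded. There are $C,c>0$, depending only on $s$ and $t$, such that:
\begin{enumerate}
\item[(i)] if $0<\eps\leq1/2$ and $|\Lambda(f_1,\ldots,f_t)|\geq\eps$, then some 1-bounded $\sigma:G\to\C$ has $|\E f_1\sigma|\geq\eps^C$ and $\|\sigma\|_{(s)}\leq\eps^{-C\log L}$;
\item[(ii)] $|\Lambda(f_1,\ldots,f_t)|\leq\|f_1\|_{U^{s+1}(G)}^{c/\log L}$.
\end{enumerate}
\end{thm}

When all the tensor powers are independent, (ii) therefore holds for every prime, since \cite{M21} gives an exponent depending only on $t$ when $p<t$.

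Part (ii) follows from (i). Indeed, (i) and Lemma \ref{l:norms} give $\|f_1\|_{U^{s+1}}\geq(|\Lambda|/2)^{O(\log L)}$. Apply this to the functions $f_i^{\otimes m}$ on $G^m$, take $m$th roots and let $m\to\infty$.

To prove (i), put $\rho:=\log L\cdot\log(1/\eps)$, and call $\sigma$ \emph{tame} if it is 1-bounded and $\|\sigma\|_{(s)}\leq\exp(O(\rho))$.

\subsection{Setting up the induction}
We may delete forms which vanish modulo $p$ and merge proportional ones. By \eqref{e:hyp}, this does not involve $\psi_1$. Both $\Lambda$ and \eqref{e:hyp} depend only on the column space of the coefficient matrix, so we may also discard variables until $D\leq t$.

For each $i$ we have $\Lambda(f_1,\ldots,f_t)=\E f_ig_i$, where the \emph{dual function} $g_i(y)$ is the average of $\prod_{j\neq i}f_j(\psi_j(x))$ over the solutions of $\psi_i(x)=y$. It is 1-bounded. If $a\in\F_p^D$ satisfies $\psi_i(a)=1$, then $g_i(y)=\E_{w\in\ker\psi_i}\prod_{j\neq i}f_j(\psi_j(a)y+\psi_j(w))$, whence
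\begin{equation}\label{e:dual}
\|g_i\|_{(k)}\leq\prod_{j\neq i}\|f_j\|_{(k)}.
\end{equation}
We may \emph{exchange} $f_i$ for any function that correlates with $g_i$, and $|\Lambda|$ stays large.

Let $k_0:=\max(s,t-2)$ and $i\geq2$. If $|\Lambda|$ is large then so is $\|g_i\|_2^2$, which is the value of $\Lambda$ with $\overline{g_i}$ in place of $f_i$. By Theorem \ref{t:gvn}, $\|g_i\|_{U^{k_0+1}}$ is large. By Lemma \ref{l:norms} we may therefore exchange $f_2,\ldots,f_t$, in turn, for functions with $\|f_i\|_{(k_0)}\leq1$. It remains to prove the following.

\begin{prop}\label{p:ind}
Let $s\leq k\leq k_0$. For every $G$, if $f_1$ is 1-bounded, $\|f_i\|_{(k)}\leq1$ for $i\geq2$, and $|\Lambda(f_1,\ldots,f_t)|$ is large, then $f_1$ correlates with a tame function.
\end{prop}

For $k=s$ the function $g_1$ is tame by \eqref{e:dual}. For the rest of the section, let $k>s$ and assume the proposition for $k-1$. Put $n:=k-1\geq s$, and note that $k<p$.

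\subsection{Pure functions}
Given $A\subset G^n$, a map $\xi:A\to\widehat G$ and a cylinder product $c$ on $G^{n+1}$, define
\[\phi_{A,\xi,c}(x):=\E_{z_0+\cdots+z_n=x}\,1_A(z)e(\xi(z)\cdot z_0)c(z_0,z),\qquad z=(z_1,\ldots,z_n).\]
We record three facts. First, for suitable cylinder products $c_{w_0,w}$,
\begin{equation}\label{e:expand}
\phi_{A,\xi,c}(z_0+\cdots+z_n+u)=\E_{w_0+\cdots+w_n=u}\,1_A(z+w)e(\xi(z+w)\cdot z_0)c_{w_0,w}(z_0,z).
\end{equation}
Second, if $g$ is 1-bounded then $\Delta_zg(z_0)$ is $g(z_0+\cdots+z_n)$ times a cylinder product. Hence for some $c$,
\begin{equation}\label{e:match}
\E\,g\,\phi_{A,-\xi,c}=\E_z1_A(z)\big|\widehat{\Delta_zg}(\xi(z))\big|.
\end{equation}
Third, the $2^k$th power of the box norm of $g(z_0+\cdots+z_n)1_E(z)e(\zeta(z)\cdot z_0)$ equals
\begin{equation}\label{e:box}
\E_{z,z'}\,1[z,z'\text{ span a box in }E]\;\big|\widehat{\Delta_{z'-z}g}(-\partial\zeta(z,z'))\big|^2.
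\end{equation}

Call $\phi_{A,\xi,c}$ \emph{pure} if $A$ is dense and $\xi$ extends to a separately Freiman map on a set $A^+\supset A$ with the following property. For all $q_0,q_4\in A$, there is a dense set of triples $(q_1,q_2,q_3)\in(G^n)^3$ such that $q_j,q_{j+1}$ span a box in $A^+$ for $0\leq j\leq3$.

A \emph{product} of a function $f$ on $G$ means a function on $G^m$ of the form
\[\tilde f(y)=\prod_{r=1}^Mf(\ell_r(y)+u_r)^{[\iota_r]}.\]
Here $u_r\in G$, $\iota_r=\pm1$, the $\ell_r$ are integer linear forms, and $m$, $M$ and the coefficients of the $\ell_r$ are $O(1)$. Its \emph{symbol} is the integer polynomial $\sum_r\iota_r\ell_r^k$. The product is \emph{null} if its symbol is zero. A null product of a polynomial phase of degree $k$ has degree less than $k$. Pure functions have a similar property.

\begin{lemma}\label{l:pure}
Let $g$ be 1-bounded.
\begin{enumerate}
\item[(i)] If $\|g\|_{U^{k+1}}$ is large, then $g$ correlates with a pure function.
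\item[(ii)] If $g:G^m\to\C$ correlates with a null product of a pure function, then $\|g\|_{U^k}$ is large.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Take $A^+$ and $\xi$ from Lemma \ref{l:freiman}. By Lemma \ref{l:grid}, a dense set of pairs span a box in $A^+$. Lemma \ref{l:paths}, applied to this relation, supplies $A$. Now use \eqref{e:match}.

(ii) Let the pure function be $\phi_{A,\xi,c}$. Write $y=y_0+\cdots+y_n$ and $\by=(y_1,\ldots,y_n)\in(G^m)^n$. Expand each factor by \eqref{e:expand} and fix the shifts by pigeonholing. We obtain $w_r\in G^n$ such that
\begin{equation}\label{e:corr}
g(y_0+\cdots+y_n)1_E(\by)e(\zeta(\by)\cdot y_0)
\end{equation}
has a large correlation $\gamma$ with a cylinder product, where
\[E:=\{\by:\ell_r(\by)+w_r\in A\text{ for all }r\},\qquad\zeta(\by):=\sum_r\iota_r\,\xi(\ell_r(\by)+w_r)\circ\ell_r.\]

We cover most of $E$ by sets on which $\zeta$ is flat. Let $\cL$ be the set of integer forms in $m$ variables whose coefficients have magnitude at most the largest occurring in the $\ell_r$. Choose $v_{l,\ell}\in G$ (for $l\in[n]$, $\ell\in\cL$) and $v^{r,1},v^{r,2},v^{r,3}\in G^n$ independently and uniformly. Put $v^{r,0}:=w_r$ and $v^{r,4}:=(v_{l,\ell_r})_{l\in[n]}$. Let $E_v$ consist of the $\by\in E$ such that
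\begin{enumerate}
\item[(a)] the grid $\prod_l\{\ell(y_l)+v_{l,\ell}:\ell\in\cL\}$ lies in $A$;
\item[(b)] $\ell_r(\by)+v^{r,j}$ and $\ell_r(\by)+v^{r,j+1}$ span a box in $A^+$, for all $r$ and $0\leq j\leq3$.
\end{enumerate}
For each $\by\in E$, (a) has large probability by Lemma \ref{l:grid}. Given (a), so does (b), by purity.

Suppose that $\by,\by'$ span a box in $E_v$. For $\ell^1,\ldots,\ell^n\in\cL$, let $\beta(\ell^1,\ldots,\ell^n)$ be the alternating sum of $\xi$ over the box spanned by $(\ell^l(y_l)+v_{l,\ell^l})_l$ and $(\ell^l(y'_l)+v_{l,\ell^l})_l$. This box lies in $A$, by (a) at each vertex of the original box. Since slopes are additive, $\beta$ is additive in each argument within $\cL$. It is therefore the restriction of a multilinear map on $(\Z^m)^n$.

By (b), we can change the shift $v^{r,0}$ into $v^{r,4}$ one coordinate at a time, keeping the shifted box spanned by $\ell_r(\by),\ell_r(\by')$ inside $A^+$. No such change alters the alternating sum of $\xi$. Hence
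\[\partial\zeta(\by,\by')=\sum_r\iota_r\,\beta(\ell_r,\ldots,\ell_r)\circ\ell_r=0,\]
because $\sum_r\iota_r\ell_r^{\otimes k}=0$ over $\Z$. So $\zeta$ is flat on $E_v$.

Some $\eps^{-O(1)}$ of the sets $E_v$ cover $E$ up to a set of density $\gamma/2$. Making them disjoint and pigeonholing, we may replace $E$ in \eqref{e:corr} by a set on which $\zeta$ is flat, keeping a large correlation. Then \eqref{e:box} is large, and it is at most $\E_h|\E\Delta_hg|^2=\|g\|_{U^k}^{2^k}$.
\end{proof}

For $i\geq2$ we have $\|f_i\|_{(k)}\leq1$, so $\|g_i\|_{U^{k+1}}$ is large. We may thus exchange $f_2,\ldots,f_t$ in turn for pure functions $\phi_i=\phi_{A_i,\xi_i,c_i}$. Let $\chi$ be the resulting dual function at the first position. Then $f_1$ correlates with $\chi$. The next lemma is our only use of the inductive hypothesis.

\begin{lemma}\label{l:null}
If a 1-bounded $g:G^m\to\C$ correlates with a null product of $\chi$, then $\|g\|_{U^k}$ is large and $g$ correlates with a tame function.
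\end{lemma}
\begin{proof}
For $x\in(G^m)^D$ we have
\[\chi\big(\ell_r(\psi_1(x))+u_r\big)=\E_{w\in G^D:\,\psi_1(w)=u_r}\prod_{i\geq2}\phi_i\big(\ell_r(\psi_i(x))+\psi_i(w)\big).\]
Substitute this for each $r$ and fix the variables $w$. We find that $|\Lambda(g,\tilde\phi_2,\ldots,\tilde\phi_t)|$, formed on $G^m$, is large for some null products $\tilde\phi_i$ of the $\phi_i$. By Lemmas \ref{l:pure}(ii) and \ref{l:norms}, we may exchange each $\tilde\phi_i$ for a function with $\|\cdot\|_{(k-1)}\leq1$. The first claim follows from \eqref{e:dual}, and the second from Proposition \ref{p:ind} for $k-1$.
\end{proof}

\subsection{The frequencies of $\chi$}
\begin{lemma}\label{l:nu}
There are a dense set $A\subset G^n$, a separately Freiman map $\xi:A\to\widehat G$ and a function $\nu:G^n\times\widehat G\to[0,1]$ such that:
\begin{enumerate}
\item[(i)] every line which meets $A$ does so in a dense subset of that line;
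\item[(ii)] $|\widehat{\Delta_z\chi}(\xi(z))|$ and $\nu(z,\xi(z))$ are large for all $z\in A$;
\item[(iii)] $\sum_\zeta\nu(z,\zeta)\leq1$ for all $z$, and $\omega_y(z):=\sum_\zeta\nu(z,\zeta)e(\zeta\cdot y)$ is tame on $G^n$ for all $y\in G$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\|\chi\|_2$ is large, the null product $\Delta_y\chi$ correlates with its conjugate for a dense set of $y$. For these $y$, Lemma \ref{l:null} shows that $\|\Delta_y\chi\|_{U^k}$ is large. So $\|\chi\|_{U^{k+1}}$ is large. Take $A_0$ and $\xi$ from Lemma \ref{l:freiman}. Then
\[\E_z1_{A_0}(z)\big|\widehat{\Delta_z\chi}(\xi(z))\big|^2=\E_{x,y}\E_z1_{A_0}(z)e(-\xi(z)\cdot y)\Delta_z\Delta_y\chi(x)\]
is large. For fixed $x,y$, the function $z\mapsto\Delta_z\Delta_y\chi(x)$ is a null product. By Lemma \ref{l:null}, there are tame functions $\sigma_y$ on $G^n$ such that $\E_z1_{A_0}(z)e(-\xi(z)\cdot y)\sigma_y(z)$ is nonnegative for all $y$ and large for a dense set of $y$.

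Put $\nu(z,\zeta):=|\E_y\sigma_y(z)e(-\zeta\cdot y)|^2$. Then (iii) follows from Parseval's identity and the formula $\omega_y=\E_{y'}\sigma_{y+y'}\overline{\sigma_{y'}}$. Also $\nu(z,\xi(z))$ is large on a subset of $A_0$ of large density $\alpha$. From this subset, repeatedly remove the points of any line on which the density is positive but less than $\alpha/2n$. At most half of the points are lost, and we let $A$ be the remainder.
\end{proof}

From now on $A$ and $\xi$ are fixed. A \emph{formula} is a formal expression
\[\Phi(z)=\sum_{r=1}^M\iota_r\,\xi(z_{S_r}+v_r),\]
with $M=O(1)$, $\iota_r=\pm1$, $v_r\in G^n$ and $S_r\subset[n]$. The sets $S_r$ are its \emph{scopes}. It is \emph{defined at} $z$ if every $z_{S_r}+v_r$ lies in $A$. An equality between values of formulas includes the assertion that they are defined.

The hypothesis \eqref{e:hyp} and the bound $L$ enter through the following lemma.

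\begin{lemma}\label{l:flat}
There are $v\in G^n$ and a dense set $E\subset G^n$ such that the formula
\[\Phi_0(z):=\sum_{S\subset[n]}(-1)^{n-|S|}\xi(z_S+v)\]
is defined on $E$, and $E$ is a disjoint union of $\exp(O(\rho))$ sets on each of which $\Phi_0$ is $T$-flat for all $|T|\geq s$.
\end{lemma}
\begin{proof}
Put $A_1:=A$ and $\xi_1:=-\xi$. By \eqref{e:match}, some $\phi_1=\phi_{A_1,\xi_1,c_1}$ correlates with $\chi$, so $|\Lambda(\phi_1,\ldots,\phi_t)|$ is large. Write the variable of $\Lambda$ as $x_0+\cdots+x_n$ and put $\bx=(x_1,\ldots,x_n)\in(G^D)^n$. Expand by \eqref{e:expand}, fix the shifts $w_i$, and use \eqref{e:box} with $g=1$. We find a dense set of boxes on which $\sum_i\xi_i(\psi_i(\bx)+w_i)\circ\psi_i$ is defined and has alternating sum zero. Fix one corner $\bx^*$, write the opposite corner as $\bx^*+\bx$, and put $v_i:=\psi_i(\bx^*)+w_i$. The map
\[\zeta_i(z):=\sum_S(-1)^{n-|S|}\xi_i(z_S+v_i)\]
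is separately Freiman on its natural domain $B_i$. Writing $a_{ij}$ for the coefficients of $\psi_i$, we have
\begin{equation}\label{e:rel}
\sum_ia_{ij}\,\zeta_i(\psi_i(\bx))=0\qquad(j\in[D])
\end{equation}
for all $\bx$ in a set $\cE$ of large density $\gamma$. We take $v:=v_1$, so that $\Phi_0=-\zeta_1$.

We claim that if $\cE'\subset\cE$ has density at least $\gamma/2$, then $\psi_1(\cE')$ contains a set of density $\exp(-O(\rho))$ on which $\zeta_1$ is $T$-flat for all $|T|\geq s$. This suffices: as $\psi_1$ preserves the uniform measure, we can then choose disjoint such sets until their union has density at least $\gamma/2$.

Let $\cA$ consist of $0$, $\pm1$ and the integers $\pm\lfloor|a_{ij}|/2^r\rfloor$, $\pm\lceil|a_{ij}|/2^r\rceil$ with $r\geq0$. Then $|\cA|=O(\log L)$, and every element $a\geq2$ is a sum of two smaller positive elements. Discard from $\cE'$ each $\bx$ for which some line through some $\psi_i(\bx)$ meets $B_i$ in density less than $\gamma/4tn$. This loses density at most $\gamma/4$.

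Choose $u_{i,l,a}\in G$ independently and uniformly. Let $B_i'$ be the set of $z\in B_i$ which stay in $B_i$ when $z_l$ is replaced by $az_l+u_{i,l,a}$, for each $l\in[n]$ and $a\in\cA$. Each remaining $\bx$ has $\psi_i(\bx)\in B_i'$ for all $i$ with probability at least $(\gamma/4tn)^{tn|\cA|}$. Fix a choice for which the set $\cE''$ of such $\bx$ has density $\exp(-O(\rho))$.

Let $\lambda$ be the slope of $\zeta_i$ on a line. If $h$ is a difference of two points of $B_i'$ on that line, then $\lambda(ah)$ is defined for all $a\in\cA$, and so $\lambda(ah)=a\lambda(h)$ by induction on $|a|$. Consequently, for any $h\in G$ such that $a_{ij}h$ and $a_{ij'}h$ are both such differences,
\begin{equation}\label{e:slope}
a_{ij'}\lambda(a_{ij}h)=\lambda(a_{ij}a_{ij'}h)=a_{ij}\lambda(a_{ij'}h).
\end{equation}

Let $e_1,\ldots,e_D$ be the standard basis. Choose $h_l\in G$ and $x_{l,j}\in G^D$ independently and uniformly, and form the grid
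\[\prod_{l=1}^n\{x_{l,j},\;x_{l,j}+h_le_j:j\in[D]\}.\]
For $F\geq0$ on $G^D$, each function $h\mapsto\E_xF(x)F(x+he_j)$ has nonnegative Fourier coefficients and mean at least $(\E F)^2$. Their product over $j$ thus has mean at least $(\E F)^{2D}$. By Lemma \ref{l:grid}, the grid lies in $\cE''$ with probability $\exp(-O(\rho))$.

Suppose that it does. Fix $T$ with $|T|=s$, and fix any grid values for the coordinates outside $T$. For $\mathbf j\in[D]^T$, let $\beta_i(\mathbf j)$ be the alternating sum of $\zeta_i\circ\psi_i$ over the $T$-box with sides $\{x_{l,j_l},x_{l,j_l}+h_le_{j_l}\}$. Apply \eqref{e:slope} in each direction $l\in T$. Since $\psi_i\neq0$ modulo $p$, we get $\beta_i(\mathbf j)=\beta_i\prod_{l\in T}a_{ij_l}$ for some $\beta_i\in\widehat G$. Now \eqref{e:rel} gives $\sum_i\psi_i^{\otimes(s+1)}\otimes\beta_i=0$, and so $\beta_1=0$ by \eqref{e:hyp}.

Pick $j$ with $a_{1j}\neq0$ modulo $p$. The image under $\psi_1$ of $\prod_l\{x_{l,j},x_{l,j}+h_le_j\}$ is a uniformly random box in $G^n$. With probability $\exp(-O(\rho))$, it lies in $\psi_1(\cE')$ and $\zeta_1$ has alternating sum zero on each of its $s$-dimensional faces. Fix one corner by pigeonholing. By \eqref{e:mobius}, on the set of admissible opposite corners $\zeta_1$ is a sum of functions of fewer than $s$ coordinates each. This proves the claim.
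\end{proof}

\subsection{Finding a simple formula with few questions}
On each piece in Lemma \ref{l:flat} the map $\Phi_0$ is simple, but the pieces are arbitrary sets. We now show that a simple formula valid at a given point can be found by asking $O(1)$ questions about $\xi$, each with only $\exp(O(\rho))$ likely answers. The function $\nu$ will turn these questions into tame functions.

All random variables below take finitely many values, and $H$ and $I$ denote entropy and mutual information. For a random point $Z$ of a finite set $X$, put $\df(Z|W):=\log|X|-H(Z|W)\geq0$. The \emph{fibres} of $Z$ over $W$ are the supports of $Z$ conditioned on the values of $W$.

Let $Z$ be a random point of $G^n$, and let $\Pi_0$ be a random variable, representing what is known initially. A \emph{procedure} for $(Z,\Pi_0)$ is a sequence of random variables $Y_1,\ldots,Y_J$ with $J=O(1)$. Writing $\Pi_j:=(\Pi_0,Y_1,\ldots,Y_j)$, we require each $Y_j$ to be of one of two kinds.
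\begin{itemize}
\item A \emph{guess}: $\Pr(Y_j=y\mid Z,\Pi_{j-1})\leq\eps^{-O(1)}\kappa_j(y\mid\Pi_{j-1})$ for some probability distributions $\kappa_j(\cdot\mid\Pi_{j-1})$.
\item A \emph{query}: $Y_j$ is the value at $Z$ of a formula determined by $\Pi_{j-1}$, and $H(Y_j|\Pi_{j-1})=O(\rho)$.
\end{itemize}
We call $\Pi_J$ the \emph{transcript}. We always realise a procedure so that, given $(Z,\Pi_0)$, it is independent of all random variables introduced earlier.

\begin{lemma}\label{l:locate}
Let $P\subset[n]$, and let $\cT$ be a family of nonempty subsets of $[n]$ closed under taking supersets. Suppose that $\df(Z|W)=O(\rho)$. Let $\Phi$ be a random formula, determined by $W$, which on each fibre of $Z$ over $W$ is defined and $T$-flat for all $T\in\cT$. Put $\Pi_0:=(\Phi,Z_{P^c})$. Then there is a procedure for $(Z,\Pi_0)$ whose transcript determines a formula $\Theta$ with no scope in $\cT$ and with
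\[\Theta(Z)=\Phi(Z),\qquad I(\Theta;Z|\Phi)=O(\rho).\]
\end{lemma}
\begin{proof}
Since $\Theta$ is independent of $W$ given $(Z,\Phi)$, the conclusion implies
\begin{equation}\label{e:defadd}
\df(Z|W,\Theta)=\df(Z|W)+I(\Theta;Z|W)\leq\df(Z|W)+I(\Theta;Z|\Phi)=O(\rho).
\end{equation}
We induct on $|P|$ and, for fixed $P$, on the number of $l\in P$ with $\{l\}\notin\cT$.

\emph{Suppose that there is no such $l$.} For $l=1,\ldots,n$ in turn, let $U_l$ be a conditionally independent copy of $Z_l$ given $W$, $U_1,\ldots,U_{l-1}$ and the other coordinates of $Z$. Then $U$ and $Z$ span a box in the fibre. Each copying step at most doubles the deficiency, given $W$, of the tuple of all coordinates so far. Hence
\[\df(Z|U,W)\leq\df(Z,U|W)\leq2^n\df(Z|W).\]
The expression $\Theta^*(z):=\sum_{T\notin\cT}\partial_T\Phi(U,z)$ is a formula in $z$, determined by $(U,W)$. It has no scope in $\cT$, and so no scope meeting $P$. By \eqref{e:mobius} and flatness, $\Theta^*(Z)=\Phi(Z)=:Y$. Thus $Y$ is a function of $(Z,\Pi_0)$ and also of $(\Theta^*,\Pi_0)$. It follows that
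\[H(Y|\Pi_0)\leq I(\Theta^*;Z|\Pi_0)\leq I(\Theta^*;Z|\Phi)\leq\df(Z|U,W)=O(\rho).\]
So $Y$ is a query. Next draw $\Theta$ afresh from the law of $\Theta^*$ given $(\Pi_0,Y)$, which is a guess. The triples $(\Theta,\Pi_0,Y)$ and $(\Theta^*,\Pi_0,Y)$ have the same law. Therefore $\Theta(Z)=Y$, and
\[I(\Theta;Z|\Phi)=I(\Theta;Z_{P^c},Y|\Phi)=I(\Theta^*;Z_{P^c},Y|\Phi)\leq I(\Theta^*;Z|\Phi)=O(\rho).\]

\emph{Now suppose that $l\in P$ and $\{l\}\notin\cT$.} Let a formula $\Omega$ be defined at $z$, and let $z'$ lie on the $l$-line through $z$. To \emph{move} $\Omega$ to $z'$, we choose the $l$th coordinate of each shift $v_r$ afresh, uniformly subject to $z'_{S_r}+v_r\in A$. By Lemma \ref{l:nu}(i), a dense set of choices is allowed. So the resulting formula $\Omega'$ is a guess once $\Omega$ is known. For the same reason, adding $\Omega'$ to any conditioning which determines $\Omega$ raises the deficiency of $Z$ by only $O(\log(1/\eps))$. As $\xi$ is separately Freiman, we have, term by term,
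\begin{equation}\label{e:move}
\Omega'(\tilde y)-\Omega'(y)=\Omega(\tilde x)-\Omega(x)
\end{equation}
whenever $x,\tilde x,y,\tilde y$ lie on one $l$-line, $\tilde y-y=\tilde x-x$, and all four values are defined.

Let $h$ be an independent uniform point of the $l$th coordinate axis, and put $Z':=Z+h$. The coordinate $Z'_l$ is uniform and independent of $(Z,\Pi_0)$, and it is our first guess. Our second guess is the formula $\Phi'$ obtained by moving $\Phi$ to $Z'$. With $W':=(W,h,\Phi')$ we have $\df(Z'|W')=\df(Z|W')=O(\rho)$. By \eqref{e:move}, $\Phi'$ is $T$-flat on the fibres of $Z'$ over $W'$ for all $T$ in
\[\cT':=\{T\in\cT:l\in T\}.\]
Apply the inductive hypothesis to $Z',W',\Phi',\cT'$ and $P\setminus\{l\}$. Its initial data $(\Phi',Z_{P^c},Z'_l)$ are already known, and a formula in $Z'$ is a formula in $Z$ once $Z'_l$ is known. So we may append the resulting procedure to ours. It yields $\Theta'$ with no scope in $\cT'$ and with $\Theta'(Z')=\Phi'(Z')$.

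Delete from $\Theta'$ the terms whose scopes omit $l$, move what is left to $Z$, and call the result $\Theta''$. Put $W'':=(W',\Theta',\Theta'')$. By \eqref{e:defadd}, $\df(Z|W'')=\df(Z'|W'')=O(\rho)$. If $x,\tilde x$ lie in one fibre of $Z$ over $W''$ and on one $l$-line, then \eqref{e:move} gives
\[\Phi(\tilde x)-\Phi(x)=\Phi'(\tilde x+h)-\Phi'(x+h)=\Theta'(\tilde x+h)-\Theta'(x+h)=\Theta''(\tilde x)-\Theta''(x).\]
So $\Phi-\Theta''$ is $\{l\}$-flat on these fibres. The scopes of $\Theta''$ contain $l$ and are not in $\cT'$, so they are not in $\cT$, and none contains a member of $\cT$. Hence $\Phi-\Theta''$ is also $T$-flat on these fibres for every $T\in\cT$.

Finally, apply the inductive hypothesis to $Z$, $W''$, $\Phi-\Theta''$, the family $\cT\cup\{T:l\in T\}$ and the same $P$. Append its procedure, and call its output $\Theta'''$. Then $\Theta:=\Theta''+\Theta'''$ has no scope in $\cT$ and satisfies $\Theta(Z)=\Phi(Z)$. By \eqref{e:defadd}, $I(\Theta;Z|\Phi)\leq\df(Z|W'',\Theta''')=O(\rho)$.
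\end{proof}

\begin{lemma}\label{l:simulate}
There are finitely many functions $w_\tau:G^n\to[0,1]$, and formulas $\Theta_\tau$ whose scopes have size less than $s$, such that $\sum_\tau w_\tau\leq1$, $\sum_\tau\|w_\tau\|_{(s)}\leq\exp(O(\rho))$, and
\[\E_z\sum_\tau w_\tau(z)\,1[\Theta_\tau(z)=\Phi_0(z)]\quad\text{is large}.\]
\end{lemma}
\begin{proof}
Let $Z$ be uniform on the set $E$ of Lemma \ref{l:flat}, and let $W$ be the piece containing $Z$. Then $\df(Z|W)=O(\rho)$. Apply Lemma \ref{l:locate} to $\Phi_0$ with $P=[n]$ and $\cT=\{T:|T|\geq s\}$, so that $\Pi_0$ is constant. Let $\Theta_\tau$ be the output for the transcript $\tau$.

Call $\tau$ \emph{typical} if each of its answers to a query has probability at least $1/R$ given the preceding part of $\tau$. By Markov's inequality, for some $R=\exp(O(\rho))$ the transcript is typical with probability at least $1/2$.

For typical $\tau$, let $w_\tau(z)$ be a product with one factor for each step. A guess with value $y$ contributes the constant $\kappa_j(y\mid\Pi_{j-1})$. A query of $\sum_r\iota_r\xi(z_{S_r}+v_r)$ with answer $\eta$ contributes
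\[\sum_{\zeta_1,\ldots,\zeta_M:\ \sum\iota_r\zeta_r=\eta}\ \prod_r\nu(z_{S_r}+v_r,\zeta_r)=\E_y\,e(-\eta\cdot y)\prod_r\omega_{\iota_ry}(z_{S_r}+v_r).\]
By Lemma \ref{l:nu}, this factor is nonnegative and tame, and its sum over $\eta$ is at most 1. It is large if the formula takes the value $\eta$ at $z$.

Given the earlier steps, at most $R$ answers to a query occur in typical transcripts. Summing over the steps from last to first gives the two upper bounds. If $\tau$ is typical and $(z,\tau)$ occurs with positive probability, then $\Theta_\tau(z)=\Phi_0(z)$ and $w_\tau(z)\geq\eps^{O(1)}\Pr(\Pi_J=\tau\mid Z=z)$. Since $E$ is dense, the last claim follows.
\end{proof}

\subsection{Completing the induction}
Extend $\xi$ by zero, and define the 1-bounded function
\[\sigma(z_0,z):=\sum_\tau w_\tau(z)\,e(-\Theta_\tau(z)\cdot z_0).\]
Let $b(z_0,z):=\E_x\Delta_{z_0}\Delta_z\chi(x)=\sum_\zeta|\widehat{\Delta_z\chi}(\zeta)|^2e(\zeta\cdot z_0)$, and consider
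\[\prod_{S\subset[n]}b(z_0,z_S+v)^{[(-1)^{n-|S|}]}.\]
Its Fourier coefficients in $z_0$ are nonnegative. By Lemma \ref{l:nu}(ii), the coefficient at $\Phi_0(z)$ is large wherever $\Phi_0$ is defined. So this function correlates with $\sigma$, by Lemma \ref{l:simulate}. Fixing the variable $x$ in each factor, we find that $\sigma$ correlates with a product $\tilde\chi$ of $\chi$ on $G^k$. Only the factor $S=[n]$ contributes to the symbol of $\tilde\chi$, which is therefore $k!\,z_0z_1\cdots z_n$.

For $x=(x_0,\ldots,x_s)\in G^{s+1}$ and each map $\pi:\{0,\ldots,n\}\to\{0,\ldots,s\}$, put
\[\ell(x):=k!\,(x_0+\cdots+x_s),\qquad M_\pi x:=(k!^n\,x_{\pi(0)},x_{\pi(1)},\ldots,x_{\pi(n)}).\]
As $k<p$, the point $\ell(x)$ is uniform in $G$. With independent uniform $u_\pi\in G^k$, we therefore have
\[\E_{x,(u_\pi)}(f_1\chi)(\ell(x))\prod_\pi\overline{(\sigma\tilde\chi)(M_\pi x+u_\pi)}=(\E f_1\chi)\big(\overline{\E\sigma\tilde\chi}\big)^{(s+1)^k},\]
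which has large modulus. Fix the $u_\pi$ so that the average over $x$ still does. Expanding $\ell(x)^k$ shows that $\chi(\ell(x))\prod_\pi\overline{\tilde\chi(M_\pi x+u_\pi)}$ is a null product. By Lemma \ref{l:null}, there is a tame $\sigma'$ on $G^{s+1}$ such that $f_1(\ell(x))$ correlates with the 1-bounded function
\[F(x):=\sigma'(x)\prod_\pi\overline{\sigma(M_\pi x+u_\pi)}.\]

Each term of $\Theta_\tau(z)\cdot z_0$ involves at most $s$ of $z_0,\ldots,z_n$. After the substitution $(z_0,z)=M_\pi x+u_\pi$, it omits one of $x_0,\ldots,x_s$. So $e(-\Theta_\tau(z)\cdot z_0)$ becomes a cylinder product, and Lemma \ref{l:norms} gives
\[\|F\|_\cyl\leq\|\sigma'\|_{(s)}\Big(\sum_\tau\|w_\tau\|_{(s)}\Big)^{(s+1)^k}\leq\exp(O(\rho)).\]
Rescale the variables by $k!$ and apply Lemma \ref{l:norms}(ii). The function $y\mapsto\E_{\ell(x)=y}F(x)$ is then tame, and it correlates with $f_1$. This proves Proposition \ref{p:ind}, and with it Theorem \ref{t:ff}.\qed

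\section{Proof of Theorem \ref{t:main}}\label{s:int}
Suppose that the average exceeds $\eps$ in modulus. Keep a set of variables whose columns form a basis for the column space of the coefficient matrix, and fix the others by pigeonholing. The hypothesis on $\psi_1$ is preserved, and now $D\leq t$. Absorb the constant terms by translating the $f_i$, so that each is supported on some interval of $2N+1$ integers. It suffices to show that
\[\|f_1\|_{U^{s+1}(\Z/p\Z)}\geq\eps^{O(\log\min(L,1/\eps))}\]
for some prime $p>4N$.

If $N\leq1/\eps$, take $p\leq8N$. Then $\|f_1\|_{U^{s+1}}\geq\|\widehat{f_1}\|_\infty\geq\|f_1\|_\infty/p\geq\eps^2/8$, and we are done. So assume that $N>1/\eps$. Let $L_0\geq1$ be the largest magnitude of a remaining coefficient. Varying the corresponding variable shows that the average is at most $1/L_0+1/(2N+1)$. Hence $L_0\leq\min(L,2/\eps)$.

The support of $f_i$ meets $\psi_i([-N,N]^D)$, so it lies in $[-3tL_0N,3tL_0N]$. Choose a prime $p\leq\eps^{-O(1)}N$ exceeding both $6tL_0N$ and $t!\,L_0^{t(s+1)}$. No nonzero minor of the matrix with rows $\psi_i$, or of that with rows $\psi_i^{\otimes(s+1)}$, is divisible by $p$. Thus \eqref{e:hyp} holds, and the $\psi_i$ span the dual of $\F_p^D$.

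Let $w$ be the convolution of $1_{[-N,N]}$ with the uniform probability measure on the integers of magnitude at most $\eps N/2t$. Then $w$ is supported on $[-2N,2N]$, and $\sum_x|w(x)-1_{[-N,N]}(x)|\leq\eps N/t$. On $\F_p$ we have $\sum_\zeta|\widehat w(\zeta)|=O(\eps^{-1/2})$, by Cauchy--Schwarz and Parseval. There is no wraparound, so
\[\Big|\E_{x\in\F_p^D}\prod_{j=1}^Dw(x_j)\prod_{i=1}^tf_i(\psi_i(x))\Big|\geq\frac\eps2\Big(\frac{2N+1}p\Big)^D\geq\eps^{O(1)}.\]
Expand each $w$ in characters. Every character of $\F_p^D$ has the form $\prod_ie(\theta_i\psi_i(x))$, so $|\Lambda|$ is large for the functions $f_i(y)e(\theta_iy)$, for some $\theta_i\in\F_p$. Modulation does not change the $U^{s+1}$-norm. Theorem \ref{t:ff}(ii), with $\max(2,L_0)$ in place of $L$, now gives the required bound.\qed

\section{Proof of Theorem \ref{t:lower}}\label{s:lower}
Put $k:=s+1$ and $a:=\lfloor\min(L/k,\eps^{-1/20})\rfloor$, and let $m$ be the largest integer with $(10k+10)^{4m}\leq\eps^{-1/2}$. If $c$ is small enough, then $m\geq2$, $m\gg\log(1/\eps)$ and $\log(a/k)\gg\log\min(L,1/\eps)$. The system consists of the four rows
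\[x+jy,\qquad x+jy',\qquad x'+jy,\qquad x'+jay'\qquad(1\leq j\leq k),\]
with $\psi_1:=x+ky$. With $\lambda_j:=(-1)^j\binom kj$ and $\kappa:=(-1)^kk!$, we have
\begin{equation}\label{e:diff}
\sum_{j=1}^k\lambda_j(u+jv)^k=\kappa v^k-u^k.
\end{equation}

Consider a vanishing combination of the $k$th powers. Each mixed monomial occurs in only one row. By Vandermonde's determinant, the coefficients in each row are therefore a multiple of $(\lambda_j)$. So the combination is
\[\mu_1(\kappa y^k-x^k)+\mu_2(\kappa y'^k-x^k)+\mu_3(\kappa y^k-x'^k)+\mu_4(\kappa a^ky'^k-x'^k).\]
This forces $\mu_1=-\mu_2=-\mu_3=\mu_4$ and $(a^k-1)\mu_1=0$. The powers are thus independent, though only because of the factor $a^k$. We now construct a function of degree $k$ in the base-$a$ digits which does not see this factor.

Let $Q:=a^{m+1}$ and $J:=\Z\cap[0,a/10)$. We use the following fact.
\begin{quote}
$(*)$ If $U\in\Z[X]$ has degree at most $m$ and coefficients of magnitude less than $a$, and $Q$ divides $U(a)$, then $U=0$.
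\end{quote}
Let $B$ be the set of integers $u$ congruent modulo $Q$ to $U(a)$ for some $U$ of degree less than $m$ with coefficients in $J$. This $U$ is unique. For any polynomial, let $\Sigma(U)$ be the sum of the $k$th powers of its coefficients. Give the four rows the signs $\iota=+1,-1,-1,+1$. To the $j$th form of a row attach the restriction to $[-N,N]$ of
\[u\mapsto1_B(u)\exp\big(2\pi i\,\theta\iota\lambda_j\Sigma(U)\big),\]
where $\theta\in[0,1]$ is chosen below.

Suppose that all $4k$ forms take values in $B$. Apply $(*)$ to second differences in $j$. In row $r$ the polynomials are then $V_r+jW_r$, where $V_r,W_r$ have degree less than $m$ and coefficients of magnitude less than $a/5$. By $(*)$ again,
\[V_1=V_2,\qquad V_3=V_4,\qquad W_1=W_3,\qquad W_4=XW_2.\]
By \eqref{e:diff}, $\sum_j\lambda_j\Sigma(V_r+jW_r)=\kappa\Sigma(W_r)-\Sigma(V_r)$. Since $\Sigma(XW_2)=\Sigma(W_2)$, the phases of the four rows cancel. So the product of the $4k$ functions is always 0 or 1.

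The product equals 1 under the following two conditions. First, $|x|,|x'|,|y|,|ay'|\leq N/(k+1)$. Second, each variable is congruent modulo $Q$ to the value at $a$ of a polynomial of degree less than $m-1$ with coefficients in $[0,a/(10k+10))$. For sufficiently large $N$ the average is therefore at least
\[\tfrac12(k+1)^{-4}a^{-9}(10k+10)^{-4m}\geq\tfrac12(k+1)^{-4}\eps^{19/20}>\eps.\]

It remains to bound the norm of $f_1$. By $(*)$, a $k$-dimensional cube modulo $Q$ with vertices in $B$ is the same thing as an $m$-tuple of cubes in $J$, one for each digit. Cubes in $[-N,N]$ equidistribute modulo $Q$, and $\lambda_k=\pm1$. Hence
\[\lim_{N\to\infty}\|f_1\|_{U^k[-N,N]}^{2^k}=\frac{S(\theta)^m}{Q^{k+1}},\qquad S(\theta):=\sum\exp(2\pi i\,\theta\,k!\,h_1\cdots h_k),\]
where the sum runs over the cubes in $J$, with sides $h_1,\ldots,h_k$. Being a power of an unnormalised Gowers norm, $S(\theta)$ is nonnegative. Its integral over $[0,1]$ counts the cubes with some $h_j=0$, of which there are at most $ka^k$. Choose $\theta$ with $S(\theta)\leq ka^k$. For sufficiently large $N$ we obtain
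\[\|f_1\|_{U^k[-N,N]}\leq(k/a)^{m/2^k}\leq\eps^{c\log\min(L,1/\eps)},\]
as required.\qed

\appendix
\section{Results from additive combinatorics}
The material here is standard, and is recorded in the form used above. The \emph{box norm} of $F:G^{k+1}\to\C$ is given by $\|F\|_\square^{2^{k+1}}=\E_{x,x'}\prod_SF(x'_S+x_{S^c})^{[(-1)^{|S|}]}$, where $S$ runs over the subsets of $\{0,\ldots,k\}$. By the Gowers--Cauchy--Schwarz inequality \cite[Appendix B]{GT10L}, $|\E Fc|\leq\|F\|_\square$ for every cylinder product $c$.

\begin{lemma}\label{l:norms}
\begin{enumerate}
\item[(i)] The norms $\|\cdot\|_\cyl$ and $\|\cdot\|_{(k)}$ dominate the supremum norm, are submultiplicative, and are invariant under conjugation. Also $\|f\circ M\|_{(k)}\leq\|f\|_{(k)}$ for every affine map $M$.
\item[(ii)] Let $F:G^{k+1}\to\C$ and $f(y):=\E_{x_0+\cdots+x_k=y}F(x)$. Then $\|f\|_{(k)}\leq\|F\|_\cyl\leq\|F\|_{(k)}$, where the last norm is taken on the group $G^{k+1}$.
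\item[(iii)] We have $|\E gf|\leq\|g\|_{U^{k+1}}\|f\|_{(k)}$. If $g$ is 1-bounded, then $|\E gf|\geq\|g\|_{U^{k+1}}^{2^{k+1}}$ for some $f$ with $\|f\|_{(k)}\leq1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) is immediate from the definitions. The first inequality in (ii) holds because $f(x_0+\cdots+x_k)$ is an average of translates of $F$. For the second, restrict the $j$th summand in the definition of $\|F\|_{(k)}$ to the $j$th coordinate axis.

For (iii), note that $\|g\|_{U^{k+1}}$ is the box norm of $g(x_0+\cdots+x_k)$, which gives the upper bound. Fixing $x'$ in the definition of the box norm gives a cylinder product whose correlation with $g(x_0+\cdots+x_k)$ is at least $\|g\|_{U^{k+1}}^{2^{k+1}}$. Now apply (ii).
\end{proof}

\begin{thm}[Generalised von Neumann inequality; \cite{GT10L}, see {\cite[Proposition 1.1]{M18}}]\label{t:gvn}
If $t\geq2$, the forms $\psi_i$ are pairwise linearly independent modulo $p$, and the $f_i:G\to\C$ are 1-bounded, then $|\Lambda(f_1,\ldots,f_t)|\leq\min_i\|f_i\|_{U^{t-1}}$.
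\end{thm}

\begin{lemma}[after Gowers]\label{l:freiman}
Let $1\leq n=O(1)$. If $g:G\to\C$ is 1-bounded and $\|g\|_{U^{n+2}}$ is large, then there are a dense set $A\subset G^n$ and a separately Freiman map $\xi:A\to\widehat G$ such that $|\widehat{\Delta_zg}(\xi(z))|$ is large for all $z\in A$.
\end{lemma}
\begin{proof}
We have $\|g\|_{U^{n+2}}^{2^{n+2}}\leq\E_z\max_\zeta|\widehat{\Delta_zg}(\zeta)|^2$, which gives $A$ and $\xi$ without the Freiman property. We refine $A$ in each direction in turn, working on the lines where it has at least half its average density. This reduces us to the case $n=1$.

In that case the graph of $\xi$ contains $\eps^{O(1)}|G|^3$ additive quadruples (\cite[Proposition 6.1]{G01}; see \cite[Section 5]{GT08} for general groups). The Balog--Szemer\'edi--Gowers theorem and Pl\"unnecke's inequality \cite{TV} give a subset $\Gamma$ of the graph with $|\Gamma|\geq\eps^{O(1)}|G|$ and $|4\Gamma-3\Gamma|\leq\eps^{-O(1)}|G|$. As $\Gamma$ is a graph, the set $Y:=\{\zeta:(0,\zeta)\in3\Gamma-3\Gamma\}$ satisfies $|Y||\Gamma|\leq|4\Gamma-3\Gamma|$.

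For $\zeta\neq0$ and uniform $y\in G$, the distance from $\zeta\cdot y/p$ to $\Z$ is at least $1/4$ with probability at least $1/3$. So there are $O(\log(1/\eps))$ points $y_j$ such that every nonzero $\zeta\in Y$ has this property for some $y_j$. Pass to a dense subset on which each $\xi(z)\cdot y_j/p$ lies in a fixed half-open arc of length $1/12$ modulo 1. There $\xi$ is a Freiman homomorphism of order 3.
\end{proof}

\begin{lemma}\label{l:grid}
Let $x_1,\ldots,x_q$ be random points of a finite set $X$ such that $\E\prod_jF(x_j)\geq(\E_XF)^q$ for all $F\geq0$; for example, independent uniform points. If $A\subset X^n$ has density $\alpha$, then the Cartesian product of $n$ independent copies of $\{x_1,\ldots,x_q\}$ lies in $A$ with probability at least $\alpha^{q^n}$.
\end{lemma}
\begin{proof}
Apply the hypothesis, followed by Jensen's inequality, in each coordinate in turn.
\end{proof}

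\begin{lemma}[Dependent random choice]\label{l:paths}
Let $\sim$ be a symmetric relation of density $\gamma>0$ on a finite set $X$. There is $A\subset X$ of density $\gg\gamma$ such that for all $q_0,q_4\in A$, a proportion $\gg\gamma^5$ of the triples $(q_1,q_2,q_3)$ satisfy $q_0\sim q_1\sim q_2\sim q_3\sim q_4$.
\end{lemma}
\begin{proof}
Call a pair bad if its common neighbourhood has density less than $\gamma^2/20$. Let $V$ be the neighbourhood of a random point, with density $\alpha$, and let $\beta$ be the density in $X^2$ of the bad pairs inside $V$. Then $\E(\alpha^2-10\beta)\geq\gamma^2/2$, so we may fix $V$ with $\alpha^2-10\beta\geq\gamma^2/2$. Let $A$ consist of the points of $V$ with at most $|V|/4$ bad partners in $V$. Then $|A|\geq3|V|/5$. For $q_0,q_4\in A$, at least $|V|/2$ points $q_2$ form a bad pair with neither, and the claim follows.
\end{proof}

\end{document}
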